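\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Flux}{Flux}

\title[Waves in Lipschitz domains]{Spectral projectors and energy critical waves in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the defocusing quintic wave equation is globally well posed in the energy space on every bounded Lipschitz domain of $\R^3$ with Dirichlet conditions, and on every $C^{1,1}$ domain with Neumann conditions. The coefficients need only be Lipschitz. The main step is to show that the $L^q$ bounds of Smith and Sogge for the spectral projector hold at this regularity. In dimensions $2$, $3$ and $4$ the resulting bounds are optimal for every $q$. The proof uses no parametrix: it rests on a quadratic inequality for the stress tensor.
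\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain and let
$$
L=-b^{-1}\dv(b\,g\nabla\,\cdot\,).
$$
Here the function $b$ and the real symmetric matrix $g=(g^{ij})$ are Lipschitz, bounded and uniformly positive on $\R^n$. The case $L=-\Delta$ is already of interest. We realize $L$ on $L^2(\Omega,b\,dx)$ through its quadratic form, in one of two settings:
\begin{itemize}
\item[(D)] $\Omega$ is Lipschitz and the form domain is $\mathcal H^1=H^1_0(\Omega)$;
\item[(N)] $\Omega$ is $C^{1,1}$ and the form domain is $\mathcal H^1=H^1(\Omega)$.
\end{itemize}
For $n=3$ and real data we consider
\begin{equation}\label{NLW}
(\partial_t^2+L)u+u^5=0\quad\text{in }\R\times\Omega,\qquad (u,\partial_tu)_{\mid t=0}=(u_0,u_1),
\end{equation}
whose conserved energy is
$$
E_0=\int_\Omega e(u)\,dx,\qquad e(u)=b\Bigl(\frac{|\partial_tu|^2+g(\nabla u,\nabla u)}2+\frac{u^6}6\Bigr).
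$$
For smooth $\Omega$ and $L=-\Delta$, global existence is due to Burq, Lebeau and Planchon \cite{BLP} in the Dirichlet case and to Burq and Planchon \cite{BP} in the Neumann case. Later work on this equation, such as \cite{BSS,DL,LL}, also assumes a smooth boundary. We remove this assumption.

\begin{thm}\label{th1}
Let $n=3$ and assume {\rm(D)} or {\rm(N)}. For every $(u_0,u_1)\in\mathcal H^1\times L^2(\Omega)$, equation \eqref{NLW} has a unique solution in
$$
C^0(\R;\mathcal H^1)\cap C^1(\R;L^2(\Omega))\cap L^5_{\rm loc}(\R;L^{10}(\Omega)).
$$
\end{thm}

The linear input in \cite{BLP,BP} is the estimate of Smith and Sogge \cite{SS07} for the projector $\Pi_\lambda=1_{[\lambda,\lambda+1)}(\sqrt L)$. Its proof follows wave packets through their reflections on a smooth boundary, and nothing of the kind is available on a Lipschitz boundary. The estimate is nevertheless true there, and this is the core of the paper. Set
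$$
q_2=8,\qquad q_3=5,\qquad q_n=4\quad(n\ge4).
$$

\begin{thm}\label{th2}
Let $n\ge2$ and assume {\rm(D)} or {\rm(N)}. For $\lambda\ge1$,
\begin{equation}\label{proj}
\|\Pi_\lambda f\|_{L^q(\Omega)}\lesssim\lambda^{\frac{n-1}2-\frac nq}\|f\|_{L^2(\Omega)},\qquad q_n\le q\le\infty .
\end{equation}
If $n\le4$, interpolation with $q=2$ therefore gives
\begin{equation}\label{projbis}
\|\Pi_\lambda f\|_{L^q(\Omega)}\lesssim\lambda^{\frac23(n-1)(\frac12-\frac1q)}\|f\|_{L^2(\Omega)},\qquad 2\le q\le q_n .
\end{equation}
\end{thm}

\begin{rem}
The range $q\ge q_n$ is exactly the one obtained in \cite{SS07} for smooth boundaries and metrics. For rough boundaries, the earlier results of this type known to us concern planar polygons \cite{BFM}. In particular, we believe both theorems to be new for the flat Dirichlet Laplacian on general convex domains.
\end{rem}

\begin{rem}
The proof is local and applies as well to Lipschitz metrics on closed manifolds. In that setting Smith and Sogge \cite{SS94} showed that \eqref{proj} can fail for $q<2(n+2)/(n-1)$. Koch, Smith and Tataru \cite{KST} proved it for $q>(6n-2)/(n-1)$ when $n\ge3$; for $n=2$ they obtained the optimal bounds, up to logarithms when $6<q\le8$. Since $q_n=2(n+2)/(n-1)$ for $n\le4$, Theorem~\ref{th2} settles this problem in dimensions $2,3,4$, endpoint included.
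\end{rem}

\begin{rem}
The Appendix shows that \eqref{proj} and \eqref{projbis} are attained by Dirichlet eigenfunctions of convex domains. It also shows that \eqref{proj} is false for the Neumann Laplacian on some Lipschitz domain of $\R^3$, so the distinction between (D) and (N) is a real one. We do not determine the optimal range of $q$ for $n\ge5$, nor whether Theorem~\ref{th1} holds for Neumann conditions on Lipschitz domains.
\end{rem}

We write $A\lesssim B$ for $A\le CB$, $\la z\ra=(1+|z|^2)^{1/2}$, and $A:B=\sum A_{ij}B_{ij}$ for matrices. Repeated indices are summed. Functions on $\Omega$ are extended by zero. We shall use the classical Gaussian bound \cite[Chapter 3]{Da} for the kernel of $e^{-tL}$,
\begin{equation}\label{gauss}
0\le p_t(x,y)\lesssim t^{-n/2}e^{-c|x-y|^2/t},
\end{equation}
valid for $0<t\le1$, and for all $t>0$ in case (D).

\section{The spectral projector}

Here is the idea when $L=-\Delta$. Let $v$ be a solution of $\Delta v+v=0$ with Dirichlet condition. The tensor $G=\nabla v\otimes\nabla v$ is nonnegative, and $\dv G=\frac14\nabla\Delta(v^2)$ up to the force exerted by the boundary. This force is a finite measure, even if the boundary is only Lipschitz. The $2\times2$ minors built from $G(x)$ and $G(y)$ are nonnegative. Integrating them against a suitable kernel, we shall bound the $\dot H^{2-n/2}$ norm of the low frequency part of $v^2$ by the total force.

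This is a stationary relative of the interaction Morawetz inequalities of \cite{CKSTT,CGT} and of the bilinear virial identities which Planchon and Vega \cite{PV} applied to the Schr\"odinger equation on domains. The use of minors of a nonnegative tensor with controlled divergence is also the basis of Serre's compensated integrability \cite{Se}.

\subsection{A priori estimate at the boundary}

Let $\Omega$ be Lipschitz. There exist $Z\in C_c^\infty(\R^n;\R^n)$ and $\varepsilon_0>0$ with the following property: if $W\in C_c^\infty(\R^n;\R^n)$ and $\|W-Z\|_{L^\infty}\le\varepsilon_0$, then $\Phi_t=\mathrm{id}+tW$ maps $\Omega$ into $\Omega$ for small $t>0$. Indeed, take $Z=\sum\chi_ie_i$, where $(\chi_i)$ is a partition of unity near $\partial\Omega$ and $\Omega$ lies above a Lipschitz graph in the direction $e_i$ near $\operatorname{supp}\chi_i$. For $x\in\Omega$ near the boundary, each of the successive translations by $t\chi_i(x)(e_i+W(x)-Z(x))$ keeps the point in $\Omega$.

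The next lemma is a form of Rellich's inequality which requires no trace.

\begin{lem}\label{rellich}
Let $u\in H^1_0(\Omega)$ be real, and suppose that $\dv(bg\nabla u)=F$ in $\Omega$ with $F\in L^2(\Omega)$. Set
$$
\mathcal T^j_k=bg^{ij}\partial_iu\,\partial_ku-\tfrac12\delta^j_k\,b\,g(\nabla u,\nabla u).
$$
Then the distribution $\gamma_k=\partial_j\mathcal T^j_k-F\partial_ku$ on $\R^n$ is a measure, and
$$
|\gamma|(\R^n)\le C\|\nabla u\|_{L^2}^2-\varepsilon_0^{-1}\int F\,Z\cdot\nabla u .
$$
\end{lem}

\begin{proof}
The function $u$ minimizes $\int\frac12bg(\nabla w,\nabla w)+Fw$ over $w\in H^1_0(\Omega)$. For $W$ as above, $u\circ\Phi_t^{-1}$ is a competitor. Differentiating at $t=0^+$ gives
$$
B(W):=\la\gamma,W\ra+\frac12\int W^k\partial_k(bg^{ij})\partial_iu\,\partial_ju\ \ge0 .
$$
Take $W=Z\pm\varepsilon_0X$ with $\|X\|_{L^\infty}\le1$. By linearity $|B(X)|\le\varepsilon_0^{-1}B(Z)$, which is the claim.
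\end{proof}

\subsection{Reduction to frequency one}

In the next statement $g$ and $b$ have Lipschitz constant at most $h$. The implicit constants depend only on $n$ and on their upper and lower bounds.

\begin{prop}\label{main}
Let $v\in H^1(\R^n)$ be real and compactly supported. Set $k=g\nabla v$ and
$$
\rho=bv^2,\qquad G=b\,k\otimes k,\qquad \kappa=\tfrac12\bigl(b\,g(\nabla v,\nabla v)-\rho\bigr),\qquad\Sigma=G-\kappa g .
$$
Assume that $\mu=\dv\Sigma$ is a measure, that $\kappa_0=\kappa-\frac14\dv(bg\nabla(v^2))$ belongs to $L^1$, and that
\begin{equation}\label{hyp}
|\mu|(\R^n)+\|\kappa_0\|_{L^1}+h\|v\|_{H^1}^2\le M .
\end{equation}
Then $\|1_{B(0,1)}*v^2\|_{L^{q/2}}\lesssim M$ for $q_n\le q\le\infty$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{th2}, assuming Proposition \ref{main}]
Define
$$
[w]_{q,\lambda}=\|\lambda^n1_{B(0,1/\lambda)}*w^2\|_{L^{q/2}}^{1/2}.
$$
We claim that every real $w$ in the domain of $L$ satisfies
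\begin{equation}\label{quasi}
[w]_{q,\lambda}\lesssim\lambda^{\frac{n-1}2-\frac nq}\bigl(\|w\|_{L^2}+\lambda^{-1}\|(\lambda^2-L)w\|_{L^2}\bigr).
\end{equation}
This suffices. Indeed, if $u$ is real and in the range of $\Pi_\lambda$, set $w=e^{L/\lambda^2}u$. The bracket in \eqref{quasi} is $O(\|u\|_{L^2})$. By \eqref{gauss} and Cauchy--Schwarz, $u^2\lesssim(\lambda^ne^{-c\lambda^2|\cdot|^2})*w^2$, so that $\|u\|_{L^q}\lesssim[w]_{q,\lambda}$.

Consider first case (D). Let $f=(\lambda^2-L)w$ and normalize the bracket to be $1$, so that $\|\nabla w\|_{L^2}\lesssim\lambda$. Apply Lemma~\ref{rellich} with $F=b(f-\lambda^2w)$. Since $2\int bwZ\cdot\nabla w=-\int\dv(bZ)w^2$, we get $|\gamma|(\R^n)\lesssim\lambda^2$. Thus
$$
\partial_j\bigl(\mathcal T^j_k+\tfrac12\lambda^2bw^2\delta^j_k\bigr)=\gamma_k+bf\partial_kw+\tfrac12\lambda^2w^2\partial_kb
$$
has mass $O(\lambda^2)$. This remains true after raising the index $k$ with the Lipschitz matrix $g$. Moreover, testing the equation against $\psi w\in H^1_0(\Omega)$ for smooth $\psi$ gives, on all of $\R^n$,
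$$
\tfrac12b\bigl(g(\nabla w,\nabla w)-\lambda^2w^2\bigr)=\tfrac14\dv(bg\nabla(w^2))-\tfrac12bfw .
$$
Hence $v(x)=w(x/\lambda)$, with the coefficients $g(x/\lambda)$ and $b(x/\lambda)$, satisfies \eqref{hyp} with $h\sim\lambda^{-1}$ and $M\sim\lambda^{n-1}$. Scaling back gives \eqref{quasi}.

Case (N) reduces to (D) by reflection. Let $\Gamma(y')$ be a local $C^{1,1}$ parametrization of $\partial\Omega$, and let $\nu_*(y')$ be the image under $g$ of the inner normal. If $\eta$ is a mollifier, the map
$$
y\longmapsto\Gamma(y')+y_n\int\eta(s)\,\nu_*(y'-y_ns)\,ds
$$
is a local $C^{1,1}$ diffeomorphism: its first derivatives are integrals of $\nu_*(y'-y_ns)$ against test functions, plus $\nabla\Gamma$. In these coordinates $L$ keeps its form, with Lipschitz coefficients, and $g^{jn}=0$ on $\{y_n=0\}$ for $j<n$. Extend these $g^{jn}$ as odd functions of $y_n$, and $w$ and the other coefficients as even functions. The coefficients remain Lipschitz, and the equation holds across $\{y_n=0\}$. Multiplying by a smooth cutoff changes $(\lambda^2-L)w$ by $O(\|w\|_{H^1})$ in $L^2$, and produces a function to which case (D) applies in a ball. Since $[\,\cdot\,]_{q,\lambda}$ is stable under bi-Lipschitz changes of variables, a partition of unity gives \eqref{quasi}.
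\end{proof}

The rest of this section proves Proposition~\ref{main}. We put $e=v^2+|\nabla v|^2$, so that $h\int e\le M$. The letter $a$ denotes a constant matrix, ranging over a compact convex set of positive matrices which contains the values of $g$. We write
$$
\Delta_a=a^{ij}\partial_i\partial_j,\qquad |\ell|_a^2=a^{ij}\ell_i\ell_j,\qquad \tr_aG=a^{-1}:G .
$$
Note that $\tr_gG=2\kappa+\rho$.

\subsection{Morawetz estimates}

We first record how $\kappa$ is traded for $\rho$.

\begin{lem}\label{kappa}
Let $\Theta(x,a)$ be smooth, and let $\|\Theta\|$ be the supremum of $|\Theta|+|\nabla_x\Theta|+|\nabla_a\Theta|+|\nabla_x\nabla_a\Theta|$. Then
$$
\int\kappa\,\Theta(x,g(x))\,dx=\frac14\int\rho\ g(x):(\nabla_x^2\Theta)(x,g(x))\,dx+O(M\|\Theta\|).
$$
\end{lem}

\begin{proof}
Write $\kappa=\frac14\dv(bg\nabla(v^2))+\kappa_0$ and integrate by parts twice. As soon as a derivative falls on $b$ or $g$, the resulting term is $O(h\|\Theta\|\int e)$.
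\end{proof}

The next estimates are of the Morrey--Campanato type found in \cite{PeV}.

\begin{lem}\label{mor}
Uniformly in $x\in\R^n$ and $R\ge1$, with $z=y-x$,
$$
\frac1R\int_{|z|<R}e(y)\,dy+\int\frac{e(y)}{\la z\ra^2}\,dy+\int\frac{|z\wedge k(y)|^2}{\la z\ra^3}\,dy\lesssim M .
$$
\end{lem}

\begin{proof}
Let $m=(R^2+|z|^2)^{1/2}$. Its derivatives of order $j\ge1$ are $O(m^{1-j})$, and $\nabla^2m:G=bm^{-3}(|z\wedge k|^2+R^2|k|^2)$. By Lemma~\ref{kappa},
$$
\int\nabla^2m:G=-\la\mu,\nabla m\ra+\int\kappa\,g:\nabla^2m\lesssim M+\int\rho\,m^{-3}.
$$
Next use $\rho=bg(\nabla v,\nabla v)-2\kappa$, and Lemma~\ref{kappa} with $\Theta=R^2m^{-3}$, for which $\|\Theta\|\lesssim1$ and $|\nabla^2\Theta|\lesssim m^{-3}$. We obtain
$$
\int\bigl(|z\wedge k|^2+R^2e\bigr)m^{-3}\lesssim M+\int\rho\,m^{-3}.
$$
For $R$ larger than a fixed constant, the last term is absorbed by the left side. This bounds the first and third terms of the statement. The second follows from the first by dyadic summation.
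\end{proof}

For a general kernel of size $\la z\ra^{-1}$, Lemma~\ref{mor} would lose a logarithm. There is no loss for kernels which vanish in the radial direction.

\begin{lem}\label{kernel}
Let $K$ be a bounded function with values in symmetric matrices. Assume that $K=K_0+O(|z|^{-2})$ for $|z|\ge1$, where $K_0$ is smooth, homogeneous of degree $-1$, and $z\cdot K_0(z)z=0$. Then
$$
\sup_x\Bigl|\int K(y-x):G(y)\,dy\Bigr|\lesssim M .
$$
\end{lem}

\begin{proof}
Let $X$ be a smooth vector field equal to $K_0(z)z$ for $|z|\ge1$. In this region $X$ is homogeneous of degree $0$ and $X\cdot z=0$, hence $(\nabla X+\nabla X^T)z=-X$. So the symmetric matrix $K_0+\nabla X+\nabla X^T$ annihilates $z$, and
$$
|(K+\nabla X+\nabla X^T):G|\lesssim\la z\ra^{-3}|z\wedge k|^2+\la z\ra^{-2}e
$$
for all $z$. The integral of the right side is $O(M)$. Finally $\int\nabla X:G=-\la\mu,X\ra+\int\kappa\,g:\nabla X=O(M)$, by Lemmas~\ref{kappa} and \ref{mor}.
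\end{proof}

\subsection{The quadratic inequality}

Take a nonnegative radial $\psi\in C_c^\infty(\R^2)$ supported in $\{|\ell|\le1/2\}$, with $\int\psi^2=1$. Define $\chi_1(|\ell|)=\psi*\psi(\ell)$ and $\chi=\chi_1^2$. Then $\chi(0)=1$, $\chi$ vanishes on $[1,\infty)$, and $\chi(|\ell|)$ is the Fourier transform of a \emph{nonnegative} function $\varphi$ on $\R^2$. On $\R^n$, define a vector field $N_a$ and a symmetric matrix $H_a$ by
$$
\widehat{N_a}(\ell)=i\ell\,\chi(|\ell|_a)|\ell|_a^{-n},\qquad H_a=\nabla N_a .
$$
Thus $N_a$ is odd and $H_a$ is even. For the identity matrix, $N(z)=cz/|z|^2+O(|z|^{-3})$ at infinity, and this expansion may be differentiated. In general $N_a(z)=(\det a)^{-1/2}a^{-1/2}N(a^{-1/2}z)$. Consequently $|\partial_z^\alpha\partial_a^\beta N_a|\lesssim\la z\ra^{-1-|\alpha|}$, and the leading term of $N_a(z)$ is parallel to $a^{-1}z$.

For symmetric matrices $G,G'$ set
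\begin{align*}
\mathcal Y_a(z)[G']&=(\tr_aG')N_a(z)-a^{-1}G'N_a(z),\\
\mathcal D_a(z)[G,G']&=-G:\nabla_z\mathcal Y_a(z)[G']=\tr(H_aGa^{-1}G')-(H_a:G)\tr_aG' .
\end{align*}

\begin{lem}\label{pos}
If $G=k\otimes k$ and $G'=k'\otimes k'$, then
$$
\mathcal D_a(z)[G,G']+\mathcal D_a(z)[G',G]\ge0 .
$$
\end{lem}

\begin{proof}
By a linear change of variables we may take $a=I$. Let $\pi$ be the orthogonal projection onto a plane $P$. Then
$$
0\le\varphi(\pi z)\,|\pi k\wedge\pi k'|^2=\frac1{(2\pi)^2}\int_Pe^{iz\cdot\ell}\chi(|\ell|)\bigl(\theta\cdot((k\cdot\omega)k'-(k'\cdot\omega)k)\bigr)^2d\ell,
$$
where $\omega=\ell/|\ell|$ and $(\omega,\theta)$ is an orthonormal basis of $P$. Average over all planes. The variable $\ell$ is then distributed according to $c|\ell|^{2-n}d\ell$ on $\R^n$, and $\theta$ is uniform on the unit sphere of $\omega^\perp$. Since $(k\cdot\omega)k'-(k'\cdot\omega)k$ lies in $\omega^\perp$, we find
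$$
\int_{\R^n}e^{iz\cdot\ell}\chi(|\ell|)|\ell|^{-n}\,|(k\cdot\ell)k'-(k'\cdot\ell)k|^2\,d\ell\ge0 .
$$
Expand the square and use $\widehat H=-\ell\otimes\ell\,\chi(|\ell|)|\ell|^{-n}$.
\end{proof}

\begin{prop}\label{quad}
Define $w_a$ by $\widehat{w_a}(\ell)=\chi(|\ell|_a)|\ell|_a^{4-n}(1-\frac14|\ell|_a^2)$. Then
$$
\iint\rho(x)\rho(y)\,w_{g(x)}(x-y)\,dx\,dy\le CM^2 .
$$
\end{prop}

\begin{proof}
We write $\equiv$ for equality up to $O(M^2)$. Apply Lemma~\ref{pos} with $a=g(x)$ to $G(x)$ and $G(y)$, integrate, and exchange $x$ and $y$ in the second term. This gives $I_1+I_2\ge0$, where
$$
I_j=\iint\mathcal D_{a_j}(x-y)[G(x),G(y)]\,dx\,dy,\qquad a_1=g(x),\quad a_2=g(y).
$$
It is enough to show that $I_j\equiv-\frac14\iint\rho(x)\rho(y)w_{g(x)}(x-y)$ for $j=1,2$.

\emph{Step 1: we replace $G(x)$ by $\kappa(x)g(x)$.} Let
$$
Y(x,a)=\int\mathcal Y_a(x-y)[G(y)]\,dy .
$$
The leading term of $\mathcal Y_a(z)[k\otimes k]$ vanishes when $k=z$, and this holds for every $a$. Lemma~\ref{kernel} thus applies to each component of $Y$ and of $\nabla_aY$, and
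$$
|Y|+|\nabla_aY|\lesssim M .
$$
The contribution of $\Sigma(x)$ to $I_1$ is
$$
-\int\Sigma:(\nabla_xY)(x,g(x))\,dx=\la\mu,Y(\cdot,g(\cdot))\ra+O\Bigl(hM\int e\Bigr)\equiv0 .
$$
Its contribution to $I_2$ is $\la\mu,\widetilde Y\ra$, where $\widetilde Y(x)=\int\mathcal Y_{g(y)}(x-y)[G(y)]\,dy$. Since $|g(x)-g(y)|\la x-y\ra^{-1}\lesssim h$, we have
$$
\widetilde Y(x)=Y(x,g(x))+O\Bigl(h\int e\Bigr)=O(M).
$$
Therefore
$$
I_j\equiv\iint\kappa(x)\,\mathcal D_{a_j}(x-y)[g(x),G(y)]\,dx\,dy .
$$

\emph{Step 2: we replace $\kappa(x)$ by $\rho(x)$.} The integral in $y$ has the form $\Theta(x,g(x))$. As $\mathcal D_a=O(\la z\ra^{-2})$, together with its derivatives, Lemma~\ref{mor} gives $\|\Theta\|\lesssim M$. By Lemma~\ref{kappa},
$$
I_j\equiv\frac14\iint\rho(x)\,(\Delta_{g(x)}\mathcal D_{a_j})(x-y)[g(x),G(y)]\,dx\,dy .
$$
From now on all kernels are $O(\la x-y\ra^{-4})$. We may therefore exchange $g(x)$ and $g(y)$ freely in them, at the cost of
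$$
h\iint e(x)e(y)\la x-y\ra^{-3}dx\,dy\lesssim M^2 .
$$
Write $a=g(x)$ and $s_a=\Delta_a(a:H_a)$, so that $\widehat{s_a}=\chi(|\ell|_a)|\ell|_a^{4-n}$. Since $\mathcal D_a[a,G']=H_a:G'-(a:H_a)\tr_aG'$, we obtain
$$
I_j\equiv\frac14\iint\rho(x)\Bigl(\Delta_aH_a(x-y):G(y)-s_a(x-y)(2\kappa+\rho)(y)\Bigr)dx\,dy .
$$

\emph{Step 3: the variable $y$.} The contribution of $\Sigma(y)$ to the first term is
$$
\frac14\iint\rho(x)\,\Delta_aN_a(x-y)\cdot d\mu(y)\,dx\equiv0,
$$
by Lemma~\ref{mor}. So $G(y)$ may be replaced there by $\kappa(y)g(y)$, and then by $\kappa(y)a$. This leaves
$$
I_j\equiv-\frac14\iint\rho(x)\,s_a(x-y)\,(\kappa+\rho)(y)\,dx\,dy .
$$
Apply Lemma~\ref{kappa} in the variable $y$ to $\Theta(y)=\int\rho(x)s_{g(x)}(x-y)\,dx$, which satisfies $\|\Theta\|\lesssim M$, and replace $g(y)$ by $g(x)$ once more. Since $s_a+\frac14\Delta_as_a=w_a$, the result follows.
\end{proof}

\subsection{End of the proof of Proposition \ref{main}}

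Fix a radial Schwartz function $\Psi\ge0$ with $\Psi(0)>0$, such that $\widehat\Psi$ is supported in a small ball on which $\chi_1(|\ell|_a)\ge1/2$ for all $a$. Let $\sigma=\Psi*\rho$. Since $1_{B(0,1)}*v^2$ is dominated by finitely many translates of $\sigma$, it is enough to prove $\|\sigma\|_{L^{q/2}}\lesssim M$.

For small $c>0$ we can write $\widehat{w_a}=c|\ell|^{4-n}\widehat\Psi^2+\widehat{r_a}^{\,2}$, where
$$
\widehat{r_a}=\chi_1(|\ell|_a)|\ell|_a^{2-\frac n2}\Bigl(1-\frac{|\ell|_a^2}4-c\,\frac{|\ell|^{4-n}}{|\ell|_a^{4-n}}\frac{\widehat\Psi(\ell)^2}{\chi(|\ell|_a)}\Bigr)^{1/2}.
$$
This is a real, even, compactly supported symbol of order $2-n/2$ at the origin, smooth elsewhere and smooth in $a$. Hence $|r_a|+|\nabla_ar_a|\lesssim\la z\ra^{-2-n/2}$, and
\begin{multline*}
\Bigl|\int r_{g(\zeta)}(\zeta-x)\,r_{g(\zeta)}(\zeta-y)\,d\zeta-(r_{g(x)}*r_{g(x)})(x-y)\Bigr|\\
\lesssim h\int\la\zeta-x\ra^{-1-\frac n2}\la\zeta-y\ra^{-2-\frac n2}d\zeta\lesssim h\la x-y\ra^{-2}.
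\end{multline*}
The first kernel on the left defines a nonnegative quadratic form. The error contributes $O(M^2)$ when integrated against $\rho(x)\rho(y)$. Proposition~\ref{quad} now yields
\begin{equation}\label{sob}
\int|\ell|^{4-n}|\widehat\sigma(\ell)|^2\,d\ell\lesssim M^2 .
\end{equation}
On the other hand, Lemma~\ref{mor} gives $\|\sigma\|_{L^\infty}\lesssim M$, and $\int_{B(x,R)}\sigma\lesssim MR$ for all $R>0$. By interpolation it remains to treat $q=q_n$.

If $n\ge4$, then \eqref{sob} gives $\|\sigma\|_{L^2}\lesssim M$, because $\widehat\sigma$ has bounded support.

If $n=2$ or $3$, we use the level set proof of the refined Sobolev inequality \cite{GMO}. Let $\sigma_R$ be a smooth truncation of $\sigma$ to frequencies $\lesssim1/R$, so that $\|\sigma_R\|_{L^\infty}\le CMR^{1-n}$. Given $\tau>0$, choose $R$ with $CMR^{1-n}=\tau/2$. Then
$$
|\{\sigma>\tau\}|\le4\tau^{-2}\|\sigma-\sigma_R\|_{L^2}^2\lesssim\tau^{-2}\int_{M|\ell|^{n-1}\gtrsim\tau}|\widehat\sigma|^2d\ell .
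$$
The exponent $r=q_n/2=(n+2)/(n-1)$ satisfies $(n-1)(r-2)=4-n>0$. Multiplying by $\tau^{r-1}$ and integrating in $\tau$,
$$
\|\sigma\|_{L^r}^r\lesssim M^{r-2}\int|\ell|^{4-n}|\widehat\sigma|^2d\ell\lesssim M^r .
$$
This proves Proposition~\ref{main}, and with it Theorem~\ref{th2}.\qed

\section{Local existence}

From now on $n=3$. Let $P=L^{1/2}$ in case (D) and $P=(1+L)^{1/2}$ in case (N).

\begin{prop}\label{str}
Let $I$ be an interval of length at most $1$, and let $u$ solve $(\partial_t^2+L)u=F\in L^1(I;L^2)$ with data $(u_0,u_1)\in\mathcal H^1\times L^2$ at its left endpoint. Then $(u,\partial_tu)\in C^0(\overline I;\mathcal H^1\times L^2)$ and
\begin{equation}\label{S1}
\|u\|_{L^5L^{10}}+\|(u,\partial_tu)\|_{L^\infty(H^1\times L^2)}\lesssim\|(u_0,u_1)\|_{H^1\times L^2}+\|F\|_{L^1L^2}.
\end{equation}
In case {\rm(D)} one also has
\begin{equation}\label{S2}
\|u\|_{L^5L^{10}}\lesssim\|(u_0,u_1)\|_{H^1\times L^2}+\|P^{7/10}F\|_{L^{5/4}(I\times\Omega)}.
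\end{equation}
\end{prop}

\begin{proof}
We follow \cite{BLP}. The embedding $H^{3/10}\subset L^5$ on the circle, Minkowski's inequality and Theorem~\ref{th2} with $q=5$ give
$$
\Bigl\|\sum_{j\ge0}e^{ijt}\Pi_jf\Bigr\|_{L^5((0,2\pi)\times\Omega)}^2\lesssim\sum_j\la j\ra^{3/5}\|\Pi_jf\|_{L^5}^2\lesssim\|P^{7/10}f\|_{L^2}^2 ;
$$
the term $j=0$ is bounded by \eqref{gauss}. The operator $\sqrt L-\sum j\Pi_j$ is bounded and commutes with $L$. By Duhamel's formula, $e^{it\sqrt L}P^{-7/10}$ therefore maps $L^2(\Omega)$ to $L^5(I\times\Omega)$. By \eqref{gauss} the kernel of $P^{-3/10}$ is $O(|x-y|^{3/10-3})$, so this operator maps $L^5$ to $L^{10}$. This proves \eqref{S1}.

By the $TT^*$ argument and the Christ--Kiselev lemma \cite{CK}, the retarded operator with kernel $e^{\pm i(t-s)P}P^{-7/5}$ maps $L^{5/4}(I\times\Omega)$ to $L^5(I\times\Omega)$. Writing $P^{-1}=P^{-3/10}P^{-7/5}P^{7/10}$ gives \eqref{S2}.
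\end{proof}

Since $\|u^5-v^5\|_{L^1L^2}\lesssim(\|u\|_{L^5L^{10}}+\|v\|_{L^5L^{10}})^4\|u-v\|_{L^5L^{10}}$, the contraction principle and \eqref{S1} give the following.

\begin{cor}\label{loc}
In cases {\rm(D)} and {\rm(N)}, equation \eqref{NLW} has a unique maximal solution which belongs locally in time to the class of Theorem~\ref{th1}. It conserves the energy, and it extends beyond any finite time up to which its $L^5L^{10}$ norm is finite.
\end{cor}

To use \eqref{S2} we need a nonlinear estimate. We prove it by Hedberg's pointwise method \cite{He}, which avoids any description of the domain of $P^{7/10}$.

\begin{lem}\label{hed}
In case {\rm(D)}, every $u\in H^1_0(\Omega)\cap L^{10}$ satisfies
$$
\|P^{7/10}(u^5)\|_{L^{5/4}}\lesssim\|u\|_{L^{10}}^4\|u\|_{L^6}^{3/10}\|\nabla u\|_{L^2}^{7/10}.
$$
\end{lem}

\begin{proof}
Let $F=u^5$, let $\mathcal M$ be the maximal function, and let $d=d(x)$ be the distance to $\partial\Omega$. For almost every $x$ and all $R$, the mean of $|F-F(x)|$ over $B(x,R)$ is $O(R\,\mathcal M(\nabla F)(x))$. Since $F$ vanishes on a fixed proportion of $B(x,2d)$, it follows that $|F(x)|\lesssim d\,\mathcal M(\nabla F)(x)$.

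Comparison on $B(x,d)$ with the supersolution $(|y-x|^2+Ct)/d^2$ shows that
$$
0\le1-e^{-tL}1(x)\lesssim\min(1,t/d^2)\le\sqrt t/d .
$$
Write $F(x)-e^{-tL}F(x)=e^{-tL}(F(x)-F)(x)+F(x)(1-e^{-tL}1(x))$ and use \eqref{gauss}. We get
$$
|F-e^{-tL}F|\lesssim\min\bigl(\mathcal MF,\ \sqrt t\,\mathcal M(\nabla F)\bigr).
$$
As $P^{7/10}F=c\int_0^\infty(F-e^{-tL}F)\,t^{-1-7/20}dt$, this gives
$$
|P^{7/10}F|\lesssim(\mathcal MF)^{3/10}(\mathcal M\nabla F)^{7/10}.
$$
Conclude by H\"older's inequality and the maximal theorem, using $\|F\|_{L^{30/17}}\le\|u\|_{L^{10}}^4\|u\|_{L^6}$ and $\|\nabla F\|_{L^{10/9}}\le5\|u\|_{L^{10}}^4\|\nabla u\|_{L^2}$.
\end{proof}

\section{Global existence}

We use the non concentration scheme of Struwe \cite{St}, Grillakis \cite{Gr} and Shatah--Struwe \cite{ShS}, in the form given to it in \cite{BLP,BP}. There the boundary term is small because $x\cdot n(x)=O(|x|^2)$ near a boundary point, which fails for a Lipschitz boundary. We use instead that the boundary force is a finite measure in space-time, so that its mass near the blow-up time is small.

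Suppose that the forward maximal time is finite, and translate it to $0$. By Corollary~\ref{loc} and compactness, it is enough to find, for each $x_0\in\overline\Omega$, a neighborhood $V$ of $x_0$ and a time $S<0$ such that
\begin{equation}\label{goal}
u\in L^5((S,0);L^{10}(V)).
\end{equation}
After an affine change of variables, $x_0=0$ and $g(0)=I$. Constants may depend on $E_0$. We assume (D) until the last paragraph of the section, and write $u_t=\partial_tu$.

\subsection{The $L^6$ estimate}

\subsubsection{Conservation laws}
Let $u_\varepsilon$ be a regularization of $u$ in time. Testing the equation against $\psi\,\partial_tu_\varepsilon$ and $\psi u_\varepsilon$, which belong to $H^1_0(\Omega)$, gives in the limit
\begin{align}
\partial_te(u)-\dv(bu_t\,g\nabla u)&=0,\label{c1}\\
\partial_t(buu_t)-\dv(bu\,g\nabla u)&=b\bigl(u_t^2-g(\nabla u,\nabla u)-u^6\bigr),\label{c2}
\end{align}
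in the sense of distributions for $x$ in all of $\R^3$. Set $\mathcal L=\frac12(g(\nabla u,\nabla u)-u_t^2)+\frac16u^6$.

\begin{lem}\label{force}
For some $t_1<0$ there is a finite measure $\mu$ on $(t_1,0)\times\R^3$ such that
\begin{equation}\label{c3}
\partial_t(bu_t\partial_ku)-\partial_j\bigl(bg^{ij}\partial_iu\,\partial_ku-\delta^j_k\,b\mathcal L\bigr)=-\mu_k .
\end{equation}
\end{lem}

\begin{proof}
Apply Lemma~\ref{rellich} to $u_\varepsilon(t)$, with $F=b(\partial_t^2u_\varepsilon+(u^5)_\varepsilon)$, and integrate over $(t_1,t_2)$, where $t_2<0$. We have
$$
F\partial_ku_\varepsilon=\partial_t(b\,\partial_tu_\varepsilon\partial_ku_\varepsilon)-\tfrac12b\,\partial_k(\partial_tu_\varepsilon)^2+b(u^5)_\varepsilon\partial_ku_\varepsilon .
$$
The last term converges in $L^1$ to $b\,\partial_k(u^6/6)$, because $u^5\in L^1((t_1,t_2);L^2)$. Integrating by parts, we get $\limsup_{\varepsilon\to0}|\iint FZ\cdot\nabla u_\varepsilon|\lesssim E_0$, uniformly in $t_2$. So the measures given by Lemma~\ref{rellich} converge to a measure $\gamma$ of mass $O(E_0)$ on $(t_1,0)\times\R^3$. Then \eqref{c3} holds with $\mu=\gamma+(\frac12u_t^2-\frac16u^6)\nabla b$.
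\end{proof}

Multiply \eqref{c1} by $t$ and \eqref{c3} by $x^k$, and add \eqref{c2}. This gives
\begin{equation}\label{dil}
\partial_tQ+\dv J=-\tfrac13bu^6-x\cdot\mu,
\end{equation}
where
$$
Q=t\,e(u)+bu_t(x\cdot\nabla u+u),\qquad J=-b(tu_t+x\cdot\nabla u+u)\,g\nabla u+b\mathcal L\,x .
$$

\subsubsection{The flux identity}
Let $r=|x|$ and $\varrho=r-C_1r^2$. If $C_1$ is large, then $1-g(\nabla\varrho,\nabla\varrho)\ge r$ near the origin, and we work in this neighborhood. For small $t<0$, the set $D_t=\{\varrho<-t\}$ is a ball of radius $|t|+O(t^2)$.

Let $S<T<0$ and $\phi(x)=u(-\varrho(x),x)$, so that $\nabla\phi=\nabla u-u_t\nabla\varrho$. Integrating \eqref{c1} over $K_S^T=\{S<t<T,\ x\in D_t\}$ gives
\begin{equation}\label{flux}
\begin{aligned}
\Flux(S,T)&:=\int_{D_S}e(u)(S)-\int_{D_T}e(u)(T)\\
&=\int_{D_S\setminus D_T}b\Bigl(\frac{g(\nabla\phi,\nabla\phi)}2+\frac{1-g(\nabla\varrho,\nabla\varrho)}2u_t^2+\frac{\phi^6}6\Bigr)dx\\
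&\gtrsim\int_{D_S\setminus D_T}\bigl(|\nabla\phi|^2+ru_t^2+\phi^6\bigr)dx,
\end{aligned}
\end{equation}
where $u_t$ is evaluated at $t=-\varrho(x)$.

Here and in the proof of Proposition~\ref{noconc}, the computation is justified as follows. By Fubini's theorem it is valid, with $t-\eta$ in place of $t$, on the cone with vertex $(\eta,0)$ for almost every $(\eta,S,T)$. We only retain the inequalities $\Flux\ge0$ and \eqref{final}. Their terms are continuous in $(\eta,S,T)$, except for the mass of $\mu$, which is monotone. So they hold for all values of the parameters.

In particular the local energy is nonincreasing on all small cones $\{\varrho<\alpha-t\}$, $\alpha\ge0$. The same computation gives finite speed of propagation in these cones for the linear equation. Since the local energy has a limit as $T\to0^-$,
\begin{equation}\label{flux0}
\lim_{S\to0^-}\Flux(S,0^-)=0 .
\end{equation}

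\subsubsection{Non concentration}

\begin{prop}\label{noconc}
We have $\int_{D_S}u^6(S,x)\,dx\to0$ as $S\to0^-$.
\end{prop}

\begin{proof}
Take $|T|\ll|S|$ and write $\Flux=\Flux(S,T)$. Integrating \eqref{dil} over $K_S^T$,
$$
\int_{D_S}Q\ge\int_{D_T}Q+\int_{D_S\setminus D_T}(Q+J\cdot\nabla\varrho)_{\mid t=-\varrho}\,dx-C|S|\,|\mu|([S,0)\times\R^3).
$$
The first term on the right is $O(|T|)$.

If $g=I$ and $\varrho=r$, the lateral integrand is exactly $-b(r|\partial_r\phi|^2+\phi\,\partial_r\phi)$. In general $g=I+O(r)$, $\varrho=r+O(r^2)$ and $\nabla\varrho=x/r+O(r)$. Using $|\nabla u|\lesssim|\nabla\phi|+|u_t|$, we see that the integrand is bounded in absolute value by a multiple of
$$
r\bigl(|\nabla\phi|^2+ru_t^2+\phi^6\bigr)+|\phi|\bigl(|\nabla\phi|+r|u_t|\bigr).
$$
By \eqref{flux} and H\"older's inequality, its integral is $O(|S|(\Flux+\Flux^{2/3}))$.

On $D_S$, let $R$ be the radius. We may replace $g$ by $I$, $b$ by $b(0)$ and $S$ by $-R$, with an error $O(S^2)$. We then use
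$$
u_t(x\cdot\nabla u+u)\le\frac R2u_t^2+\frac1{2R}(x\cdot\nabla u+u)^2
$$
and
$$
\int_{D_S}(x\cdot\nabla u+u)^2=\int_{D_S}\bigl((x\cdot\nabla u)^2-2u^2\bigr)+R\int_{\partial D_S}u^2 .
$$
This yields
$$
\int_{D_S}Q\le-c|S|\int_{D_S}u^6+C\int_{\partial D_S}\phi^2+CS^2 .
$$
By the trace inequality on $\{R/2<r<R\}$ and \eqref{flux}, we have $\int_{\partial D_S}\phi^2\lesssim|S|(\Flux+\Flux^{1/3})$. Altogether,
\begin{equation}\label{final}
\int_{D_S}u^6\lesssim\Flux+\Flux^{1/3}+|\mu|([S,0)\times\R^3)+|S|+\frac{|T|}{|S|}.
\end{equation}
Let $T\to0$, and then $S\to0$. The flux tends to zero by \eqref{flux0}. The mass of $\mu$ tends to zero because $\mu$ is finite and the sets $[S,0)\times\R^3$ decrease to the empty set.
\end{proof}

\subsection{Global existence}

\subsubsection{Localizing the space-time estimates}
For small $\alpha\ge0$ and $S<0$, let $B_t=\{\varrho<\alpha-t\}$ and $K=\{S<t<0,\ x\in B_t\}$.

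\begin{prop}\label{boot}
There is $\varepsilon_1>0$, independent of $\alpha$ and $S$, with the following property. If $\|u(t)\|_{L^6(B_t)}\le\varepsilon_1$ for $S\le t<0$, then $u\in L^5L^{10}(K)$, and $u$ coincides in $K$ with a function $v$ such that $(v,v_t)\in C^0([S,0];H^1_0\times L^2)$.
\end{prop}

\begin{proof}
Fix $t$, and let $R$ be the radius of $B_t$. Let $\zeta$ be a cutoff equal to $1$ on $[0,1]$ and vanishing on $[2,\infty)$. Define
$$
w(x)=|u(t,x)|\ \text{ for }|x|\le R,\qquad w(x)=\zeta(|x|/R)\,|u(t,R^2x/|x|^2)|\ \text{ for }|x|>R,
$$
and set $\check u=\operatorname{sgn}(u)\min(|u|,w)$. Then $\check u=u$ on $B_t$. Also $\check u\in H^1_0(\Omega)$, because $|\check u|\le|u|$. Uniformly in $R$,
$$
\|\check u\|_{L^p}\lesssim\|u\|_{L^p(B_t)}\quad(p=6,10),\qquad\|\nabla\check u\|_{L^2}\lesssim\|\nabla u\|_{L^2}+\|u\|_{L^6}.
$$

Let $v$ solve $(\partial_t^2+L)v=-\check u^5$, with the data of $u$ at time $S$. By finite speed of propagation, $v=u$ in $K$. Let $y(T)$ be the $L^5L^{10}$ norm of $u$ on $K\cap\{t<T\}$. By \eqref{S2} and Lemma~\ref{hed},
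$$
y(T)\le C+C\varepsilon_1^{3/10}y(T)^4 .
$$
The function $y$ is continuous on $[S,0)$ and vanishes at $S$. Hence it is bounded if $\varepsilon_1$ is small. Then $\check u^5\in L^1((S,0);L^2)$, and \eqref{S1} gives the continuity of $(v,v_t)$ up to $t=0$.
\end{proof}

\subsubsection{End of the proof of Theorem \ref{th1}}
By Proposition~\ref{noconc}, Proposition~\ref{boot} applies with $\alpha=0$ when $S$ is close to $0$. Since $v$ is continuous in the energy space up to $t=0$,
$$
\int_{D_t}e(u)(t)=\int_{D_t}e(v)(t)\longrightarrow0\qquad(t\to0^-).
$$
Choose a new $S$ for which this quantity is much smaller than $\varepsilon_1^6$. The same is then true of $\int_{\{\varrho<\alpha-S\}}e(u)(S)$ for some $\alpha>0$. The local energy is nonincreasing, so Proposition~\ref{boot} applies to this larger cone. This proves \eqref{goal} with $V=\{\varrho<\alpha\}$, and Theorem~\ref{th1} in case (D).

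Finally assume (N). If $x_0\in\partial\Omega$, reflect $u$ as in the proof of Theorem~\ref{th2}. In all cases we obtain a solution $\tilde u$, for $t<0$, of an equation of the form \eqref{NLW} with Lipschitz coefficients in a ball $B$ centered at $0$. Let $U$ be the global solution of the Dirichlet problem in $B$ whose data at time $S$ are those of $\tilde u$, multiplied by a cutoff equal to $1$ near $0$.

If $|S|$ and $\alpha>0$ are small, then in $K$ the difference $\tilde u-U$ agrees with the solution of the linear Dirichlet problem with zero data and source $1_K(U^5-\tilde u^5)$. Applying \eqref{S1} on successive short time intervals gives $\tilde u=U$ in $K$. Since $U\in L^5_{\rm loc}L^{10}$, \eqref{goal} follows.\qed

\section*{Appendix}

\subsection*{Optimality of Theorem \ref{th2}}
The radial eigenfunctions of the ball saturate \eqref{proj}. For \eqref{projbis} we use a variant of the whispering gallery modes \cite{Gri}.

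Let $(r,\theta)$ be polar coordinates in the plane $(x_1,x_2)$, let $x''\in\R^{n-2}$ be the remaining variables, and consider the convex domain $\Omega=\{r+|x''|<1\}$. Minimize $\int|\nabla u|^2$ among normalized functions $u=e^{im\theta}\phi(r,x'')\in H^1_0(\Omega)$. The minimizer is an eigenfunction of $-\Delta$, with eigenvalue $\lambda^2$ say. Testing with a bump function of radius $\frac14m^{-2/3}$ centered at $(r,x'')=(1-m^{-2/3},0)$ gives $\lambda^2\le m^2+Cm^{4/3}$. On the other hand,
$$
\lambda^2\ge m^2\int r^{-2}|u|^2\ge m^2+2m^2\int(1-r)|u|^2 .
$$
So half of the mass of $u$ lies in $\Omega\cap\{1-r\lesssim m^{-2/3}\}$, a set of volume $O(m^{-2(n-1)/3})$. By H\"older's inequality, $\|u\|_{L^q}\gtrsim\lambda^{\frac23(n-1)(\frac12-\frac1q)}$ for all $q\ge2$.

\subsection*{Neumann conditions on a Lipschitz domain}
We show that \eqref{proj} can fail for $L=-\Delta$, $n=3$ and $q=5$. The example uses the classical surface waves carried by a periodic grating.

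On $\{0<s<\pi/2,\ z>\cos2s\}$, consider the form $\int|\nabla\Phi|^2$ on $H^1$ functions which vanish at $s=0$. By Neumann bracketing at $z=2$, its essential spectrum lies in $[1,\infty)$. For $\Phi=e^{-\varepsilon(z-2)_+}\sin s$ we have $\int|\nabla\Phi|^2-\Phi^2=-\pi/4+O(\varepsilon)$. Hence there is an eigenfunction $\Phi$ with eigenvalue $\omega^2\in(0,1)$. By odd and even reflections it extends to a solution of $-\Delta\Phi=\omega^2\Phi$ in $\{z>\cos2s\}$. This solution is $2\pi$-periodic in $s$, belongs to $H^1$ on each period, and satisfies the Neumann condition.

For $j\ge1$ let $\delta_j=2^{-j-3}$ and $N_j=\delta_j^{-20}$. Let $\zeta_j(x_1,x_2)$ be rescaled copies of a fixed cutoff, supported in the disjoint discs of center $(2^{-j},0)$ and radius $\delta_j$, and equal to $1$ on the concentric discs of radius $\delta_j/2$. The domain
$$
\Omega=\Bigl\{|x_1|<1,\ |x_2|<1,\ \sum_j\zeta_jN_j^{-1}\cos(2N_jx_1)<x_3<1\Bigr\}
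$$
is Lipschitz. Fix a large $j$ and drop the index. Take $\chi\in C_c^\infty(-\frac14,\frac14)$ equal to $1$ near $0$, and set
$$
\eta=\chi\Bigl(\frac{x_1-2^{-j}}\delta\Bigr)\chi(N^{1/2}x_2)\chi(x_3),\qquad\Phi_N=\Phi(Nx_1,Nx_3),
$$
together with $v=\eta\Phi_N$ and $\lambda=\omega N$. For $w\in H^1(\Omega)$,
\begin{align*}
\Bigl|\int\nabla v\cdot\nabla w-\lambda^2vw\Bigr|&=\Bigl|\int\Phi_N\nabla\eta\cdot\nabla w-w\nabla\Phi_N\cdot\nabla\eta\Bigr|\\
&\lesssim\delta^{-1}\|v\|_{L^2}\bigl(\|\nabla w\|_{L^2}+\lambda\|w\|_{L^2}\bigr),
\end{align*}
where the term containing $\partial_2\eta\,\partial_2w$ has been integrated by parts in $x_2$.

Let $v'$ be the spectral projection of $v$ on $\{|\sqrt L-\lambda|>A/\delta\}$. Choosing $w=(L-\lambda^2)^{-1}v'$ gives $\|v'\|_{L^2}\lesssim A^{-1}\|v\|_{L^2}$. Half of the mass of $v$ lies in a set of volume $O(N^{-3/2})$. So for a large fixed $A$, H\"older's inequality gives
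$$
\|v-v'\|_{L^5}\gtrsim N^{9/20}\|v\|_{L^2}.
$$
But $v-v'$ is a sum of $O(\delta^{-1})$ clusters, so \eqref{proj} would give
$$
\|v-v'\|_{L^5}\lesssim\delta^{-1/2}N^{2/5}\|v\|_{L^2}.
$$
Since $N^{1/20}=\delta^{-1}$, this is a contradiction for large $j$.

\begin{thebibliography}{99}
\bibitem{BFM} M.~Blair, G.~A.~Ford, J.~Marzuola, \emph{$L^p$-bounds on spectral clusters associated to polygonal domains}, Rev. Mat. Iberoam. 34 (2018).
\bibitem{BSS} M.~Blair, H.~Smith, C.~Sogge, \emph{Strichartz estimates for the wave equation on manifolds with boundary}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).
\bibitem{BLP} N.~Burq, G.~Lebeau, F.~Planchon, \emph{Global existence for energy critical waves in 3-D domains}, J. Amer. Math. Soc. 21 (2008).
\bibitem{BP} N.~Burq, F.~Planchon, \emph{Global existence for energy critical waves in 3-d domains: Neumann boundary conditions}, Amer. J. Math. 131 (2009); arXiv:0711.0275.
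\bibitem{CK} M.~Christ, A.~Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).
\bibitem{CGT} J.~Colliander, M.~Grillakis, N.~Tzirakis, \emph{Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. 62 (2009).
\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, T.~Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. 57 (2004).
\bibitem{Da} E.~B.~Davies, \emph{Heat kernels and spectral theory}, Cambridge Univ. Press, 1989.
\bibitem{DL} T.~Duyckaerts, D.~Lafontaine, \emph{Scattering for critical radial Neumann waves outside a ball}, arXiv:2004.08576.
\bibitem{GMO} P.~G\'erard, Y.~Meyer, F.~Oru, \emph{In\'egalit\'es de Sobolev pr\'ecis\'ees}, S\'eminaire EDP, \'Ecole polytechnique, 1996--1997.
\bibitem{Gri} D.~Grieser, \emph{$L^p$ bounds for eigenfunctions and spectral projections of the Laplacian near concave boundaries}, Thesis, UCLA, 1992.
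\bibitem{Gr} M.~Grillakis, \emph{Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity}, Ann. of Math. 132 (1990).
\bibitem{He} L.~I.~Hedberg, \emph{On certain convolution inequalities}, Proc. Amer. Math. Soc. 36 (1972).
\bibitem{KST} H.~Koch, H.~Smith, D.~Tataru, \emph{Sharp $L^p$ bounds on spectral clusters for Lipschitz metrics}, Amer. J. Math. 136 (2014).
\bibitem{LL} D.~Lafontaine, C.~Laurent, \emph{On scattering and profile decomposition for critical nonlinear waves outside weakly trapping obstacles}, arXiv:2604.15947.
\bibitem{PeV} B.~Perthame, L.~Vega, \emph{Morrey--Campanato estimates for Helmholtz equations}, J. Funct. Anal. 164 (1999).
\bibitem{PV} F.~Planchon, L.~Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{Se} D.~Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).
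\bibitem{ShS} J.~Shatah, M.~Struwe, \emph{Well-posedness in the energy space for semilinear wave equations with critical growth}, Int. Math. Res. Not. (1994).
\bibitem{SS94} H.~Smith, C.~Sogge, \emph{On Strichartz and eigenfunction estimates for low regularity metrics}, Math. Res. Lett. 1 (1994).
\bibitem{SS07} H.~Smith, C.~Sogge, \emph{On the $L^p$ norm of spectral clusters for compact manifolds with boundary}, Acta Math. 198 (2007).
\bibitem{St} M.~Struwe, \emph{Globally regular solutions to the $u^5$ Klein--Gordon equation}, Ann. Scuola Norm. Sup. Pisa 15 (1988).
\end{thebibliography}

\end{document}
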